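\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Hs}{\mathcal H}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title{Greene's residue criterion for typical twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 37J40; Secondary 37E40, 37J50}
\keywords{Converse KAM theory, Greene's criterion, cantori, uniform hyperbolicity}

\begin{abstract}
Greene proposed in 1979 that an invariant circle of a twist map is absent
exactly when the residues of the approximating periodic orbits grow
exponentially. It is known that such growth excludes a circle. We prove the
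converse for typical maps. For every irrational rotation number and almost
every potential added to a given generating function, the minimizing orbits
either fill an invariant circle or form a uniformly hyperbolic set. This
alternative also holds on an open dense set in the smooth, Gevrey and
analytic classes. For almost every potential, it holds at all irrational
rotation numbers outside a set of Hausdorff dimension at most $1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{\sc Introduction}

We write $\T=\R/\Z$, and the invariant circles considered here are the
essential ones in $\T\times\R$. For a twist map they are Lipschitz graphs, by
a theorem of Birkhoff. At each irrational rotation number, Aubry--Mather
theory provides an ordered set of minimizing orbits \cite{AL,B}. Either these
orbits fill an invariant circle, or their projection misses an interval. In
the second case their recurrent part is a Cantor set, called a
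\emph{cantorus}.

KAM theory establishes the first alternative near integrable maps. This note
describes the second one, at any distance from integrability and with no
arithmetic condition.

\subsection{Hyperbolicity in the converse KAM mechanism}

Herman \cite[Chapter II]{H} destroys circles in two steps. He creates a
hyperbolic fixed point, and then places a bump on its separatrix. Related
variational constructions are due to Mather \cite{M} and Forni \cite{F}.
Liu and Wang \cite{LW} give a Gevrey version and compare it with the sine
perturbation alone. Kong and Wang \cite{KW} show that Herman's first step does
not suffice by itself.

In these examples hyperbolicity is supplied in advance. One may ask whether
it is a general feature of destruction: is a cantorus hyperbolic as soon as
the circle is gone? Computations on the Frenkel--Kontorova model suggest so
\cite{PA}. There, the breakdown of the circle is accompanied by a
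\emph{phonon gap}, that is, a positive lower bound for the Hessian of the
action.

\subsection{On the missing half of Greene's criterion}

The question underlies the standard numerical test for invariant circles.
Let $\omega$ be irrational and let $p_n/q_n\to\omega$. Choose a point $z_n$ on a
minimizing periodic orbit of type $p_n/q_n$. Its \emph{residue} is
\[
 R_n:=\tfrac14\bigl(2-\operatorname{tr}Df^{q_n}(z_n)\bigr).
\]
Greene's criterion \cite{Gr}, for minimizing orbits as in \cite{AB}, reads
\begin{equation}\label{greene}
 f\text{ has an invariant circle of rotation number }\omega
 \quad\Longleftrightarrow\quad
 \limsup_{n\to\infty}|R_n|^{1/q_n}\le1 .
\end{equation}
MacKay \cite{Mc2} and Falcolini and de la Llave \cite{FL} proved that residues
are small near a KAM circle. Arnaud and Berger \cite{AB} proved the
implication $\Rightarrow$ for every invariant circle; see
Proposition~\ref{ab}. The implication $\Leftarrow$ is the one used to infer
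that a circle exists, and it requires hyperbolicity of cantori.

The closest results known to us are the following; see \cite{Ar} for a survey.
\begin{itemize}
\item Goroff \cite{Go} proved hyperbolicity for the standard map at large
parameters.
\item Le Calvez \cite{LC} proved it for generic maps, on an open dense set of
rotation numbers. This set consists of small neighborhoods of the rationals.
The argument does not control its measure, and does not reach a prescribed
number such as the golden mean.
\item Contreras, Figalli and Rifford \cite{CFR} proved that Aubry sets on
surfaces are hyperbolic for generic potentials in the $C^2$ topology. There
the cohomology class is fixed, rather than the rotation number.
\end{itemize}

\subsection{Statement of main results}

Fix $0<\alpha\le1$ and a function $h:\R^2\to\R$ of class $C^{2,\alpha}_{\rm loc}$ with
\[
 h(x+1,x'+1)=h(x,x'),\qquad \sup\partial_{12}h<0 .
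\]
For a potential $V\in C^2(\T)$, let $f_V$ be the twist map generated by
\[
 h_V(x,x'):=h(x,x')+V(x').
\]
For example, $h(x,x')=\frac12(x-x')^2$ gives
$f_V(x,y)=(x+y,\ y+V'(x+y))$.

Let $M_\omega(V)$ be the set of all minimal configurations with rotation number
$\omega$, recurrent or not. We call it \emph{hyperbolic} if the corresponding
orbits form a uniformly hyperbolic set. An irrational $\omega$ is
\emph{exceptional} for $V$ if $f_V$ has no invariant circle of rotation number
$\omega$ and $M_\omega(V)$ is not hyperbolic.

\subsubsection{\bf On the hyperbolicity of cantori}
A \emph{random potential} is a series
\[
 V(x)=\sum_{\nu\ge1}\bigl(A_\nu\cos2\pi\nu x+B_\nu\sin2\pi\nu x\bigr)
\]
whose coefficients are independent and have Lebesgue densities. We require
that, almost surely, the series converges in $C^2$ to a function of class
$C^{2,\alpha}$. The coefficients may be as small, and may decay as fast, as
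one wishes.

\begin{Theorem}\label{T1}
Let $V$ be a random potential.
\begin{itemize}
\item[(i)] For every irrational $\omega$, the following holds almost surely:
either $f_V$ has an invariant circle of rotation number $\omega$, or
$M_\omega(V)$ is hyperbolic.
\item[(ii)] Almost surely, the set of exceptional rotation numbers of $V$ has
Hausdorff dimension at most $1/2$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{T2}
Let $\mathcal X$ be a topological vector space that embeds continuously in
$C^{2,\alpha}(\T)$ and contains the trigonometric polynomials. Let $\omega$ be
irrational. The potentials $V\in\mathcal X$ with no invariant circle of
rotation number $\omega$ form an open set. Those for which $M_\omega(V)$ is
hyperbolic form an open dense subset of it.
\end{Theorem}

One may take for $\mathcal X$ the space $C^r$ with $2<r\le\infty$, a Gevrey
space, or the functions analytic in a given strip. By \cite{Mc1}, both
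theorems also imply that a typical cantorus has Hausdorff dimension zero.

\subsubsection{\bf On the residue criterion}

\begin{Corollary}\label{C3}
Let $V\in C^{2,\alpha}(\T)$, and let $\omega$ be irrational and not exceptional
for $V$. Then \eqref{greene} holds for $f_V$, for every sequence
$p_n/q_n\to\omega$. If there is no circle, then $|R_n|^{1/q_n}\to e^{\chi}$,
where $\chi>0$ is the Lyapunov exponent of the cantorus.

In particular, for each irrational $\omega$, Greene's criterion holds almost
surely, and on an open dense subset of $\mathcal X$.
\end{Corollary}

\begin{Remark}
The criterion is not valid for every smooth map. L.~Wang \cite{W} constructs
a $C^\infty$ twist map with an irrational invariant circle that has wandering
intervals. Add a nonnegative bump supported inside one of them. The Peierls
barrier becomes positive, so the circle disappears. The map is unchanged near
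the minimal Cantor set, whose exponent is zero by Proposition~\ref{ab}. The
exponent is upper semicontinuous in the invariant measure, so the right side
of \eqref{greene} still holds.
\end{Remark}

\begin{Remark}
The theorems cover typical perturbations of the standard map, but not the
one-parameter standard family itself: the perturbations used below are not
even. We do not know whether the set in Theorem~\ref{T1}(ii) is typically
empty. We make no claim about the smoothness of the circle when it exists.
\end{Remark}

\subsubsection{\bf Reduction to a monotone family}
The derivative of a periodic function has mean zero. However, its negative
part can be confined to a gap of the cantorus, where no minimizer sees it.
Such a potential pushes all the particles in the same direction.
Theorems~\ref{T1} and~\ref{T2} reduce to the following estimate for this
situation.

\begin{Theorem}\label{T4}
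Let $V_0,W\in C^{2,\alpha}(\T)$, and let $G$ be an open interval such that
$W'\ge1$ outside $G+\Z$. Let $T$ be a bounded open interval and $\Omega$ a
bounded set of irrationals. Put $M^t_\omega:=M_\omega(V_0-tW)$, and assume that
\begin{equation}\label{avoid}
 x_j\notin G+\Z\qquad
 (\boldsymbol x\in M^t_\omega,\ j\in\Z,\ t\in T,\ \omega\in\Omega).
\end{equation}
For each $0<\kappa<1$ there is $C>0$ with the following property. For every
irreducible fraction $p/q$ there is a Borel set $B\subset T$, of measure at most
$Cq^{-\kappa}$, such that $M^t_\omega$ is hyperbolic whenever $t\in T\setminus B$
and $\omega\in\Omega$ has $p/q$ as a convergent.
\end{Theorem}

The gap assigns a Sturmian code to each minimizer, and this code does not
change with $t$. An exchange argument shows that a small increase of $t$
outweighs any change of the code far from the origin. There are only $O(q)$
words of length comparable to $q$. Hence, for most $t$, all minimizers respond
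weakly to a change of $t$. This response is a positive supersolution for the
Hessian, and it yields the phonon gap.

Several ingredients have precedents. Monotone dependence on a force is a
static form of Middleton's no-passing rule \cite{Mi}. Weighing a boundary cost
against a bulk field is the idea of the Imry--Ma argument, made rigorous by
Aizenman and Wehr \cite{AW}. The study of minimizers under generic potentials
goes back to Ma\~n\'e \cite{Ma}.

\vspace{1em}
\noindent{\bf Organization of this note.}
Section~\ref{s2} collects facts on minimal configurations, their Hessians and
their codes. Section~\ref{s3} proves Theorem~\ref{T4}, and Section~\ref{s4}
deduces the other results. Appendix~\ref{sA} counts Sturmian words.
Appendix~\ref{sB} states the two results that we quote on hyperbolicity.

\section{\sc Minimal configurations and their codes}\label{s2}

\subsection{Facts from Aubry--Mather theory}

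A sequence $\boldsymbol x=(x_j)_{j\in\Z}$ is \emph{minimal} for $V$ if no change
of finitely many entries lowers the action $\sum h_V(x_j,x_{j+1})$. It then
solves
\[
 E^V_j(\boldsymbol x):=\partial_2h_V(x_{j-1},x_j)+\partial_1h_V(x_j,x_{j+1})=0
 \qquad(j\in\Z),
\]
and so it is the projection of an orbit of $f_V$. We use the following
standard facts \cite[\S\S3--4]{B}, \cite{M}.
\begin{itemize}
\item[(A1)] Every minimal configuration has a rotation number $\rho$, and
$|x_j-x_0-j\rho|<1$ for all $j$. Each $M_\rho(V)$ is nonempty. It is invariant
under shifting the index and under adding an integer.
\item[(A2)] If $\omega$ is irrational, there is a lift $g$ of a circle
homeomorphism of rotation number $\omega$ such that $x_{j+1}=g(x_j)$ for all
$\boldsymbol x\in M_\omega(V)$.
\item[(A3)] For irrational $\omega$, an invariant circle of rotation number
$\omega$ exists if and only if $\{x_0:\boldsymbol x\in M_\omega(V)\}=\R$.
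\end{itemize}
Minimality passes to limits, so (A1) gives a compactness property.
\begin{itemize}
\item[(A4)] Let $V_n\to V$ in $C^2$ and $\rho_n\to\rho$. If
$\boldsymbol x^n\in M_{\rho_n}(V_n)$ and $x_0^n$ is bounded, then a subsequence
converges coordinatewise to an element of $M_\rho(V)$.
\end{itemize}

\subsection{The phonon gap}

The Hessian at a minimal configuration $\boldsymbol x$ is the operator
\[
 (\Hs\xi)_j=d_j\xi_j-\beta_{j-1}\xi_{j-1}-\beta_j\xi_{j+1},
\]
where
\[
 \beta_j=-\partial_{12}h(x_j,x_{j+1})>0,\qquad
 d_j=\partial_{22}h_V(x_{j-1},x_j)+\partial_{11}h_V(x_j,x_{j+1}).
\]
Let $\lambda(\boldsymbol x)\ge0$ be the infimum of $\langle\xi,\Hs\xi\rangle$ over
finitely supported $\xi$ with $\sum\xi_j^2=1$. By Proposition~\ref{amb},
$M_\omega(V)$ is hyperbolic if and only if $\lambda$ has a positive lower bound
on it.

\begin{Lemma}\label{super}
Suppose that $0\le\delta_j\le\sigma$ and $(\Hs\delta)_j\ge\eta>0$ for all $j$.
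Then $\lambda(\boldsymbol x)\ge\eta/\sigma$.
\end{Lemma}

\begin{proof}
If $\delta_j=0$, then $(\Hs\delta)_j\le0$. Hence every $\delta_j$ is positive.
For finitely supported $\xi$, expanding the squares gives
\[
 \langle\xi,\Hs\xi\rangle
 =\sum_j\frac{(\Hs\delta)_j}{\delta_j}\,\xi_j^2
 +\sum_j\beta_j\delta_j\delta_{j+1}
   \Bigl(\frac{\xi_{j+1}}{\delta_{j+1}}-\frac{\xi_j}{\delta_j}\Bigr)^2
 \ge\frac\eta\sigma\sum_j\xi_j^2 .\qedhere
\]
\end{proof}

\begin{Lemma}\label{open}
Suppose that $\lambda\ge\gamma>0$ on $M_\omega(V)$. Then $\lambda\ge\gamma/4$ on
$M_\rho(V')$ for all $(V',\rho)$ close enough to $(V,\omega)$ in
$C^2(\T)\times\R$.
\end{Lemma}

\begin{proof}
By (A1), the $\beta_j$ have a common upper bound $\beta$ when
$|\rho-\omega|\le1$. Choose an integer $\ell$ with $2\beta/(2\ell+1)\le\gamma/4$.

Let $\boldsymbol x\in M_\rho(V')$. By (A4), as $(V',\rho)\to(V,\omega)$, every
block of $2\ell+3$ entries of $\boldsymbol x$ becomes uniformly close to a block
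of an element of $M_\omega(V)$. So we may assume that
$\langle\xi,\Hs\xi\rangle\ge\frac\gamma2\|\xi\|^2$ for all $\xi$ supported on
$2\ell+1$ consecutive sites.

For a general $\xi$, let $\xi^{(m)}$ be its restriction to $[m-\ell,m+\ell]$.
Then
\[
 \frac\gamma2(2\ell+1)\|\xi\|^2
 \le\sum_m\langle\xi^{(m)},\Hs\xi^{(m)}\rangle
 =(2\ell+1)\langle\xi,\Hs\xi\rangle+2\sum_j\beta_j\xi_j\xi_{j+1}.
\]
The last term is at most $2\beta\|\xi\|^2$, and the lemma follows.
\end{proof}

\subsection{Coding by a gap}

For irrational $\omega$, let $\Sigma_\omega$ be the set of all sequences
\[
 \bigl(\lfloor\theta+j\omega\rfloor\bigr)_{j\in\Z}
 \quad\text{and}\quad
 \bigl(\lceil\theta+j\omega\rceil-1\bigr)_{j\in\Z},\qquad\theta\in\R .
\]
These two sequences coincide unless $\theta\in\Z+\omega\Z$. In that case they
differ at exactly one index, and they are the two one-sided limits in $\theta$.

Let $G$ be an open interval and fix $z\in G$. The \emph{code} of a
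configuration $\boldsymbol x$ is the sequence
$n_j(\boldsymbol x):=\lfloor x_j-z\rfloor$.

\begin{Lemma}\label{code}
Let $\omega$ be irrational, and suppose that no element of $M_\omega(V)$ has an
entry in $G+\Z$. Then the set of codes of $M_\omega(V)$ is exactly
$\Sigma_\omega$.
\end{Lemma}

\begin{proof}
Take $g$ as in (A2). By Poincar\'e's theorem there is a continuous
nondecreasing $\Theta:\R\to\R$ with
\[
 \Theta(x+1)=\Theta(x)+1,\qquad\Theta\circ g=\Theta+\omega,\qquad\Theta(z)=0 .
\]
Let $\boldsymbol x\in M_\omega(V)$ and $\theta=\Theta(x_0)$, so that
$\Theta(x_j)=\theta+j\omega$. If $\theta+j\omega\notin\Z$, then
$n_j(\boldsymbol x)=\lfloor\theta+j\omega\rfloor$. If $\theta+j\omega=m\in\Z$, which
happens for at most one $j$, then $n_j(\boldsymbol x)$ is $m-1$ or $m$. Thus the
code lies in $\Sigma_\omega$.

The set of values $\Theta(x_0)$ is nonempty, closed and invariant under
$\Z+\omega\Z$, so it equals $\R$. Hence the codes with
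$\theta\notin\Z+\omega\Z$ all occur. The other codes are limits of these. They
occur by (A4), since $n_j$ is continuous on configurations that avoid $G+\Z$.
\end{proof}

The \emph{word of order $N$ at position $j$} of a code $(n_i)$ is the vector
$(n_{j+i}-n_j)_{|i|\le N}$.

\section{\sc Hyperbolicity along a monotone family}\label{s3}

We work under the assumptions of Theorem~\ref{T4}, and write $E^t$ for
$E^{V_0-tW}$. Two entries with the same value of $n_j$ lie in the same
component of $\R\setminus(G+\Z)$. They differ by less than one, and $W'\ge1$
between them.

Fix $K\ge1$ with the following two properties. First,
$-\partial_{12}h(x,x')\le K$ whenever $|x'-x|\le\sup_\Omega|\omega|+3$. Second,
\begin{equation}\label{taylor}
 \bigl|E^t_j(\boldsymbol x-\delta)+(\Hs\delta)_j\bigr|
 \le K\sup_i|\delta_i|^{1+\alpha}
\end{equation}
for all $t\in T$, $\omega\in\Omega$, $\boldsymbol x\in M^t_\omega$ and
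$\sup_i|\delta_i|\le1$, where $\Hs$ is the Hessian at $\boldsymbol x$. This is
possible by (A1) and Taylor's formula, since $E^t_j(\boldsymbol x)=0$.

\subsection{Comparison of minimizers}

\begin{Lemma}\label{compare}
Let $t<t+\varepsilon$ be in $T$ and let $\omega,\omega'\in\Omega$. Suppose that
$\boldsymbol x\in M^t_\omega$ and $\boldsymbol x'\in M^{t+\varepsilon}_{\omega'}$ have
the same code on $[-N,N]$, and that $x_0>x_0'$. Then
\[
 \sum_{|j|\le N}(x_j-x_j')_+\ \ge\ \frac{N^2}{16K}\min\{\varepsilon,\ x_0-x_0'\}.
\]
\end{Lemma}

\begin{proof}
Let $J$ be the largest interval of integers in $[-N,N]$ that contains $0$ and
on which $x_j>x_j'$. Put $u_j=x_j-x_j'$ on $J$ and $u_j=0$ elsewhere. Set
\[
 U_n:=\sum_{|j|\le n}u_j,\qquad \eta:=\min\{\varepsilon,u_0\}.
\]

Fix $1\le n<N$ and write $[l,r]=J\cap[-n,n]$. Exchange the entries of
$\boldsymbol x$ and $\boldsymbol x'$ on $[l,r]$. Neither action decreases, each
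being computed with its own potential. Add the two inequalities. The terms in
$V_0$ and the bonds inside $[l,r]$ cancel, and we obtain
\[
 0\le-\varepsilon\sum_{j=l}^r\bigl(W(x_j)-W(x_j')\bigr)+\Delta_{l-1}+\Delta_r,
 \qquad
 \Delta_j:=\int_{x_j'}^{x_j}\!\int_{x_{j+1}'}^{x_{j+1}}(-\partial_{12}h).
\]
Here $W(x_j)-W(x_j')\ge u_j$. If $r+1\in J$, then $r=n$ and
$\Delta_r\le Ku_nu_{n+1}$. If $r+1\notin J$, then $x_{r+1}\le x_{r+1}'$ and
$\Delta_r\le0$. The left end is treated in the same way. Therefore
\[
 \varepsilon U_n\le K(u_{-n}u_{-n-1}+u_nu_{n+1})
 \le K(U_n-U_{n-1})(U_{n+1}-U_n)\le\frac K4\,(U_{n+1}-U_{n-1})^2 .
\]
It follows that $U_{n+1}\ge U_{n-1}+2\sqrt{\eta U_{n-1}/K}$. Since
$U_{n-1}\ge\eta$ and $K\ge1$, this gives
\[
 \sqrt{U_{n+1}}\ge\sqrt{U_{n-1}}+\tfrac12\sqrt{\eta/K}.
\]
Starting from $U_0\ge\eta$, we conclude that
\[
 \sqrt{U_N}\ge\sqrt\eta\,\Bigl(1+\frac{\lfloor N/2\rfloor}{2\sqrt K}\Bigr)
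 \ge\frac{N\sqrt\eta}{4\sqrt K}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{mono}
Let $t<t'$ be in $T$ and let $\omega\in\Omega$. Every element of $M^t_\omega$
has the same code as some element of $M^{t'}_\omega$, and conversely. If
$\boldsymbol x\in M^t_\omega$ and $\boldsymbol x'\in M^{t'}_\omega$ have the same
code, then $x_j\le x_j'$ for all $j$.
\end{Lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{code}. For the second, suppose
after a shift that $x_0>x_0'$. Lemma~\ref{compare} applies for every $N$. Its
left side is at most $2N+1$, which is impossible for large $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{T4}}

\textbf{1. Parameters.}
Choose an integer $k_*$ with
\begin{equation}\label{kstar}
 \alpha\bigl(k_*(1-\kappa)-1\bigr)\ge2 .
\end{equation}
Let $C_0\ge1$ be the constant of Lemma~\ref{words} for $\Lambda=2^{k_*}$, and
put $L:=16KC_0+1$. These numbers do not depend on $p/q$. For $0\le k\le k_*$ set
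\[
 N_k:=2^kq,\qquad \sigma_k:=C_0\,q^{1-k(1-\kappa)},
\]
and for $1\le k\le k_*$ set
\[
 \varepsilon_k:=L\sigma_{k-1}q^{-2}=L\sigma_kq^{-1-\kappa}.
\]
Note that $\varepsilon_k\le\varepsilon_1=LC_0/q$.

Let $\mathcal M^t$ be the union of the sets $M^t_\omega$ over those
$\omega\in\Omega$ that have $p/q$ as a convergent. Let $\mathcal W_k$ be the set
of words of order $N_k$ in the codes of $\mathcal M^t$. By Lemma~\ref{code} it
does not depend on $t$, and by Lemma~\ref{words},
\[
 \#\mathcal W_k\le C_0q .
\]
For $w\in\mathcal W_k$, consider all $\boldsymbol x\in\mathcal M^t$ that have
$n_0(\boldsymbol x)=0$ and the word $w$ at position $0$. Let $a_w(t)$ and $b_w(t)$
be the infimum and the supremum of $x_0$ over these configurations. Both lie
in $[z,z+1]$. By Lemma~\ref{mono}, $a_w$ is nondecreasing.

By shift invariance, if $\boldsymbol x\in\mathcal M^t$ has the word $w$ at position
$j$, then
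\begin{equation}\label{shift}
 a_w(t)\le x_j-n_j(\boldsymbol x)\le b_w(t).
\end{equation}

\smallskip
\textbf{2. The excluded parameters.}
Let $T_0:=\{t:[t-\varepsilon_1,t+\varepsilon_1]\subset T\}$. For $t\in T_0$ and
$1\le k\le k_*$ define
\[
 D_k(t):=\sum_{w\in\mathcal W_k}
 \bigl(a_w(t+\varepsilon_k)-a_w(t-\varepsilon_k)+\varepsilon_k\bigr).
\]
Each $a_w$ is monotone and has oscillation at most one. Hence
\[
 \int_{T_0}D_k\,dt\le C_0q\,(2+|T|)\,\varepsilon_k
 =C_0L(2+|T|)\,q^{-\kappa}\sigma_k .
\]
Put
\[
 B:=(T\setminus T_0)\cup\bigcup_{k=1}^{k_*}\{t\in T_0:D_k(t)>\sigma_k\}.
\]
By Markov's inequality, $|B|\le Cq^{-\kappa}$ with $C$ independent of $p/q$.
From now on, fix $t\in T\setminus B$.

\smallskip
\textbf{3. Induction on the order of the words.}
Write
\[
 S_k:=\sum_{w\in\mathcal W_k}\bigl(b_w(t)-a_w(t)\bigr).
\]
Then $S_0\le\#\mathcal W_0\le\sigma_0$. We claim that, for $1\le k\le k_*$,
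\begin{equation}\label{ind}
 S_k\le\sum_{w\in\mathcal W_k}\bigl(b_w(t)-a_w(t-\varepsilon_k)\bigr)\le\sigma_k .
\end{equation}
The first inequality holds because $a_w$ is nondecreasing. To prove the
second, assume that $S_{k-1}\le\sigma_{k-1}$.

Let $w\in\mathcal W_k$. Take $\boldsymbol x\in\mathcal M^t$ and
$\boldsymbol x'\in\mathcal M^{t+\varepsilon_k}$, both with $n_0=0$ and with the word $w$
at position $0$. By Lemma~\ref{mono}, there is $\tilde{\boldsymbol x}\in\mathcal M^t$
with the same code as $\boldsymbol x'$, and $\tilde x_j\le x_j'$ for all $j$.

The codes of $\boldsymbol x$ and $\tilde{\boldsymbol x}$ agree on
$[-2N_{k-1},2N_{k-1}]$. So at each position $|j|\le N_{k-1}$ they have the same
value $n_j$ and the same word $w_j\in\mathcal W_{k-1}$. By \eqref{shift},
\[
 (x_j-x_j')_+\le(x_j-\tilde x_j)_+\le b_{w_j}(t)-a_{w_j}(t).
\]
By Lemma~\ref{words}, each word occurs at most $C_0$ times among the $w_j$.
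Therefore
\[
 \sum_{|j|\le N_{k-1}}(x_j-x_j')_+\le C_0S_{k-1}\le C_0\sigma_{k-1}.
\]
If $x_0-x_0'\ge\varepsilon_k$, Lemma~\ref{compare} would bound this sum from
below by
\[
 \frac{q^2\varepsilon_k}{16K}=\frac{L\sigma_{k-1}}{16K}>C_0\sigma_{k-1}.
\]
Thus $x_0-x_0'<\varepsilon_k$. Taking the supremum over $\boldsymbol x$ and the
infimum over $\boldsymbol x'$, we get
\[
 b_w(t)\le a_w(t+\varepsilon_k)+\varepsilon_k .
\]
The middle sum in \eqref{ind} is therefore at most $D_k(t)\le\sigma_k$. This
proves the claim.

\smallskip
\textbf{4. The supersolution.}
Put $\varepsilon=\varepsilon_{k_*}$ and $\sigma=\sigma_{k_*}$. Let
$\boldsymbol x\in\mathcal M^t$. Choose $\boldsymbol y\in\mathcal M^{t-\varepsilon}$ with the
same code, and let $\delta=\boldsymbol x-\boldsymbol y$. By Lemma~\ref{mono},
\eqref{shift} and \eqref{ind},
\[
 0\le\delta_j\le\min\{1,\sigma\}\qquad(j\in\Z).
\]
Since $E_j^{t-\varepsilon}(\boldsymbol y)=0$ and $y_j\notin G+\Z$, we have
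$E^t_j(\boldsymbol y)=-\varepsilon W'(y_j)\le-\varepsilon$. Hence \eqref{taylor} gives
\[
 (\Hs\delta)_j\ge\varepsilon-K\sigma^{1+\alpha}.
\]
By \eqref{kstar}, $\sigma^\alpha\le C_0q^{-2}$. Consequently
\[
 \frac{K\sigma^{1+\alpha}}{\varepsilon}\le\frac{KC_0}{L}\,q^{\kappa-1}\le\frac12 .
\]
Lemma~\ref{super} now yields
\[
 \lambda(\boldsymbol x)\ge\frac{\varepsilon}{2\sigma}\ge q^{-1-\kappa}
 \qquad\text{for all }\boldsymbol x\in\mathcal M^t .
\]
By Proposition~\ref{amb}, each $M^t_\omega\subset\mathcal M^t$ is hyperbolic.
\qed

\section{\sc Hyperbolicity for typical potentials}\label{s4}

\subsection{Construction of the force}

Let $G$ be an open interval of length less than one and let $I$ be a compact
interval, both with rational endpoints. Let $\mathcal U(G,I)$ be the set of
$V\in C^2(\T)$ such that no minimal configuration with rotation number in $I$
has an entry in $\overline G+\Z$. By (A4), this set is open. By (A3) and (A4),
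$f_V$ has no invariant circle of a given irrational rotation number $\omega$ if
and only if
\begin{equation}\label{cover}
 V\in\mathcal U(G,I)\ \text{ and }\ \omega\in I\qquad\text{for some pair }(G,I).
\end{equation}
There are countably many such pairs.

Let $z$ be the midpoint of $G$. Let $F_m$ be the Fej\'er kernel of degree $m$,
normalized to have mean one. For large $m$ we have $F_m(x-z)\le1/2$ outside
$G+\Z$. The function $2-2F_m(x-z)$ has mean zero, so it is the derivative of a
trigonometric polynomial $W_G$ of mean zero. Moreover, $W_G'\ge1$ outside
$G+\Z$.

For $V_0\in C^{2,\alpha}(\T)$, the set $\{t:V_0-tW_G\in\mathcal U(G,I)\}$ is a
countable union of bounded open intervals. Theorem~\ref{T4} applies to each
such interval $T$, with $\Omega=I\setminus\Q$. A given $\omega\in\Omega$ has
convergents with arbitrarily large denominators. Therefore
\begin{equation}\label{line}
 M_\omega(V_0-tW_G)\ \text{ is hyperbolic for almost every }t\in T .
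\end{equation}

\subsection{Proof of Theorems~\ref{T1} and~\ref{T2}}

\textbf{1. Theorem~\ref{T2}.}
The absence of a circle is an open condition by \eqref{cover}, and
hyperbolicity is open by Lemma~\ref{open}. Hyperbolicity implies the absence
of a circle, by Proposition~\ref{ab}. If $V_0\in\mathcal X$ has no circle of
rotation number $\omega$, choose $(G,I)$ as in \eqref{cover}. By \eqref{line},
there are arbitrarily small $t$ for which $M_\omega(V_0-tW_G)$ is hyperbolic.
This proves density.

\smallskip
\textbf{2. Theorem~\ref{T1}(i).}
We first record a consequence of Fubini's theorem. Let
$\mathcal N\subset C^2(\T)$ be universally measurable. Suppose that
$\{t:V_0-tW_G\in\mathcal N\}$ is Lebesgue null for every
$V_0\in C^{2,\alpha}(\T)$. Then a random potential lies in $\mathcal N$ with
probability zero. Indeed, condition on the Fourier coefficients of order
greater than $m=\deg W_G$. The remaining coefficients have a density on
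$\R^{2m}$, and the section of $\mathcal N$ is null on every line parallel to
$W_G$.

Fix an irrational $\omega\in I$. The set of $V\in\mathcal U(G,I)$ for which
$M_\omega(V)$ is not hyperbolic is Borel, by Lemma~\ref{open}. By \eqref{line} it
has probability zero. A countable union over the pairs $(G,I)$ gives (i).

\smallskip
\textbf{3. Theorem~\ref{T1}(ii).}
Fix $(G,I)$ and $1/2<s<1$, and choose $\kappa$ with $2-2s<\kappa<1$. Let
$\mathcal B_{p/q}$ be the set of $V\in\mathcal U(G,I)$ such that $M_\omega(V)$ is
not hyperbolic for some irrational $\omega\in I$ having $p/q$ as a convergent.
This set is the projection of a Borel subset of $C^2(\T)\times\R$, so it is
universally measurable. For each $q$, it is nonempty for only $O(q)$ values of
$p$. Put
\[
 \Phi(V):=\sum_{p/q}q^{-2s}\,\mathbf 1_{\mathcal B_{p/q}}(V).
\]
On each interval $T$ as above, Theorem~\ref{T4} gives
\[
 \int_T\Phi(V_0-tW_G)\,dt\le C\sum_{q\ge1}q^{1-2s-\kappa}<\infty .
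\]
By the observation in Step~2, $\Phi(V)<\infty$ almost surely.

Suppose that $V\in\mathcal U(G,I)$ and that $\omega\in I$ is exceptional for $V$.
Then $V\in\mathcal B_{p/q}$ and $|\omega-p/q|<q^{-2}$ for every convergent $p/q$ of
$\omega$. For any $Q$, the exceptional numbers in $I$ are thus covered by the
intervals of radius $q^{-2}$ about the fractions $p/q$ with $q\ge Q$ and
$V\in\mathcal B_{p/q}$. If $\Phi(V)<\infty$, they form a set of zero
$s$-dimensional Hausdorff measure. Take the union over $(G,I)$, and let $s$
decrease to $1/2$ along a sequence. \qed

\subsection{Proof of Corollary~\ref{C3}}

If there is a circle, the right side of \eqref{greene} holds by
Proposition~\ref{ab}.

Otherwise $M_\omega(V)$ is hyperbolic. Consider all minimizing orbits whose
rotation numbers lie in a small closed interval about $\omega$. By (A4),
Lemma~\ref{open} and Proposition~\ref{amb}, they form a compact uniformly
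hyperbolic set. On this set the function
$\phi:=\log\|Df_V|_{E^u}\|$ is continuous.

By (A4), every weak limit of the measures on the periodic orbits of the $z_n$
is supported on the orbits of $M_\omega(V)$. By (A2), these orbits carry a unique
invariant probability measure $\mu$. If $\Lambda_n$ denotes the expanding
eigenvalue of $Df_V^{q_n}(z_n)$, it follows that
\[
 \frac1{q_n}\log|\Lambda_n|\longrightarrow\chi:=\int\phi\,d\mu>0 .
\]
Since $4R_n=2-\Lambda_n-\Lambda_n^{-1}$ and $q_n\to\infty$, we obtain
$|R_n|^{1/q_n}\to e^\chi>1$.

For the last assertion, use Theorem~\ref{T1}(i) and Theorem~\ref{T2}. The
potentials with a circle form a closed subset of $\mathcal X$. Its interior,
together with the potentials for which $M_\omega(V)$ is hyperbolic, is open and
dense. \qed

\section{\sc AI declaration}

This note, including its proofs, was written by an AI system.

\appendix

\section{\sc The arithmetic of the codes}\label{sA}

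For an irreducible fraction $p/q$, let $\Sigma(p/q)$ be the union of the sets
$\Sigma_\omega$ over all irrationals $\omega$ that have $p/q$ as a convergent.

\begin{Lemma}\label{words}
For every integer $\Lambda\ge1$ there is $C_0\ge1$ such that the following
holds for all $p/q$ and all $q\le N\le\Lambda q$.
\begin{itemize}
\item[(i)] The codes in $\Sigma(p/q)$ contain at most $C_0q$ words of order $N$
in all.
\item[(ii)] In any one of these codes, a given word of order $N$ occurs at no
more than $C_0$ of the positions $|j|\le N$.
\end{itemize}
\end{Lemma}

\begin{proof}
Both statements concern finite blocks, so it suffices to treat the codes
$(\lfloor\theta+j\omega\rfloor)_j$ with $\theta\notin\Z+\omega\Z$. Let $\theta_j$
be the fractional part of $\theta+j\omega$. The word at position $j$ is
$(\lfloor\theta_j+i\omega\rfloor)_{|i|\le N}$.

(i) Let $m=\lfloor q\theta_j\rfloor\in\{0,\dots,q-1\}$. Since
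$|\omega-p/q|<q^{-2}$,
\[
 \Bigl|\theta_j+i\omega-\frac{m+ip}q\Bigr|<\frac{\Lambda+1}q\qquad(|i|\le N).
\]
So the $i$th entry of the word equals $\lfloor(m+ip)/q\rfloor$, unless $m+ip$ is
congruent modulo $q$ to an integer in $[-\Lambda,\Lambda]$. As $p$ is invertible
modulo $q$, this happens for at most $(2\Lambda+1)^2$ indices $i$. Each of the
corresponding entries takes at most $2\Lambda+3$ values. There are therefore at
most $q(2\Lambda+3)^{(2\Lambda+1)^2}$ words.

(ii) Every multiple of $1/q$ is at distance less than $1/q$ from a point of
\[
 P:=\{-i\omega:0\le i<q\}+\Z .
\]
Hence every open interval of length $3/q$ meets $P$. If the words at positions
$j$ and $j'$ agree, no point of $P$ lies between $\theta_j$ and $\theta_{j'}$.
Thus $|\theta_j-\theta_{j'}|\le3/q$.

On the other hand, the best-approximation property of convergents gives
$\operatorname{dist}(k\omega,\Z)>1/(2q)$ for $0<k<q$. So a word occurs at most
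seven times among $q$ consecutive positions, and at most $7(2\Lambda+1)$ times
among the positions $|j|\le N$.
\end{proof}

\section{\sc Results from \cite{AMB} and \cite{AB}}\label{sB}

\subsection{Phonon gap and hyperbolicity}
The following is the theorem of Aubry, MacKay and Baesens \cite{AMB}.

\begin{Proposition}\label{amb}
A compact invariant set of a twist map with a $C^2$ generating function is
uniformly hyperbolic if and only if there is $\gamma>0$ such that
$\|\Hs\xi\|\ge\gamma\|\xi\|$ for all $\xi\in\ell^2(\Z)$, along all of its orbits.
\end{Proposition}

On minimizing orbits $\Hs$ is nonnegative, so the condition reads
$\lambda\ge\gamma$.

\subsection{Irrational invariant circles}
The following is due to Arnaud and Berger \cite{AB}.

\begin{Proposition}\label{ab}
Suppose that a $C^{1,\alpha}$ symplectic twist map has an invariant circle with
irrational rotation number $\omega$. Then the invariant probability measure on
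this circle has zero Lyapunov exponents. Moreover, if $p_n/q_n\to\omega$, the
residues of minimizing periodic orbits of type $p_n/q_n$ satisfy
$\limsup|R_n|^{1/q_n}\le1$.
\end{Proposition}

\end{document}
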